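\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\vrad}{\operatorname{vrad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\EE}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title[Separability threshold of the Bures ensemble]{The sharp separability threshold of the Bures ensemble and its $\theta$-deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $\theta$-deformed Bures ensemble of Forrester and Li defines a random density matrix. The case $\theta=1$ is the Bures--Hall ensemble, and the case $\theta=2$ is the ensemble of random induced states. For states on $(\mathbb C^d)^{\otimes k}$ with $d$ large, it is shown that entanglement disappears abruptly when the Laguerre parameter passes $d^{2k-1}/E_k^2$, for every $\theta>0$. The constant $E_k$ is explicit, and is proportional to the ground state energy of the spherical $2k$-spin glass. For two parties the threshold is $0.0776\ldots d^3$. This determines the asymptotic value of the threshold of Aubrun, Szarek and Ye. As further consequences, the volume radius of the set of separable states is found with its exact constant in the Hilbert--Schmidt case, and with its exact order in the Bures case and for all $\theta$.
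\end{abstract}
\maketitle

\section{Introduction}
The Bures ensemble is studied in random matrix theory for its Pfaffian structure and for its relation to the Cauchy two-matrix model \cite{FK}. Its origin is in quantum information theory, where it describes a density matrix about which nothing is known \cite{Hall,SZ}. Forrester and Li \cite{FL} placed it in a family with eigenvalue probability density function (PDF) proportional to
\begin{equation}\label{pdf}
\prod_{1\le i<j\le N}\frac{x_j-x_i}{x_j+x_i}\,(x_j^\theta-x_i^\theta)\prod_{j=1}^N x_j^ae^{-x_j},\qquad x_j>0,\quad \theta>0,\quad a>-1,
\end{equation}
and computed the partition function, the correlations and their hard edge limit. With $U$ an independent Haar distributed unitary matrix, (\ref{pdf}) specifies a random state
\[
\rho=X/\tr X,\qquad X=U\diag(x_1,\dots,x_N)U^*.
\]
This family contains both standard models of a random mixed state. For $\theta=1$ and $a=s-N-\frac12$ it is the Bures--Hall ensemble with an environment of dimension $s$ \cite{SK}, and $a=-\frac12$ gives the volume measure of the Bures metric. For $\theta=2$ the pair interaction is $(x_j-x_i)^2$. The choice $a=s-N$ then gives the induced states \cite{ZS}, and $a=0$ gives the Hilbert--Schmidt (Lebesgue) measure.

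A basic purpose of these ensembles, going back to \.Zyczkowski, Horodecki, Sanpera and Lewenstein \cite{ZHSL}, is to say how common entanglement is. Fix $k\ge2$, put $N=d^k$ and identify $\mathbb C^N$ with $(\mathbb C^d)^{\otimes k}$. For a unit product vector $\psi=v_1\otimes\dots\otimes v_k$ write $e_\psi=\psi\psi^*$, and let $\cS$ be the convex cone generated by the $e_\psi$. A state is separable if it lies in $\cS$, and entangled otherwise. We write
\[
P_d(a,\theta)=\mathbb P(\rho\in\cS).
\]

Aubrun, Szarek and Ye \cite{ASY} proved that induced states pass from being typically entangled to being typically separable at a threshold value of $s$. For $k=2$ they located it between $cd^3$ and $Cd^3\log^2d$, and for general $k$ they obtained the corresponding bounds with $d^{2k-1}$. Exact constants are known for tractable relaxations of separability, such as the value $4d^2$ for positivity of the partial transpose \cite{Au}. To our knowledge none has been found for separability itself.

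For fixed $a$ the question is one of volume. Szarek \cite{Sz} and Aubrun and Szarek \cite{AS06} showed that $P_d(0,2)^{1/N^2}$ has the order $(d/N)^{1/2}$, without identifying the constant. For the Bures measure, Ye \cite{Ye} obtained a lower bound of order $(d/N)^{1/2}$ and an upper bound of order $(d/N)^{1/4}$.

In this work we determine the threshold exactly. It is expressed through the number $E_k>0$ defined by
\begin{equation}\label{Ek}
E_k^2=\min_{\zeta>0}\ 2k\Big(1+\frac{2k}{\zeta}\Big)\log(1+\zeta).
\end{equation}
Thus $E_2^2=12.87\ldots$ and $E_3^2=23.0\ldots$. The ratio $E_k/\sqrt{2k}$ is the ground state energy of the spherical $2k$-spin glass \cite{CS,ABC}.

\begin{theorem}\label{T1}
Fix $k\ge2$, $\theta>0$ and $\epsilon\in(0,1)$, and put $a_*=d^{2k-1}/E_k^2$. As $d\to\infty$,
\begin{align*}
P_d(a,\theta)&\to0\quad\text{uniformly for } -1<a\le(1-\epsilon)a_*,\\
P_d(a,\theta)&\to1\quad\text{uniformly for } a\ge(1+\epsilon)a_*.
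\end{align*}
\end{theorem}

In particular, Bures--Hall states and induced states on $\mathbb C^d\otimes\mathbb C^d$ both become separable at the environment dimension $s\sim0.0776\ldots d^3$.

\begin{theorem}\label{T2}
Fix $k\ge2$, $\theta>0$ and $a>-1$, and put $c_\theta=\sqrt\theta\,(\sqrt e/2)^{(\theta-1)/2}$. Then
\[
c_\theta E_k\le\liminf_{d\to\infty}\sqrt{N/d}\;P_d(a,\theta)^{1/N^2}\le\limsup_{d\to\infty}\sqrt{N/d}\;P_d(a,\theta)^{1/N^2}<\infty .
\]
For $\theta=2$ and $a\ge0$ the limit exists and equals $c_2E_k=e^{1/4}E_k$.
\end{theorem}

For the Bures measure, where $c_1=1$, this shows that Ye's lower bound has the correct order.

Both theorems rest on a statement about the Gaussian unitary ensemble. Let $\cV$ be the real space of Hermitian operators on $(\mathbb C^d)^{\otimes k}$ with $\langle A,B\rangle=\tr AB$, and let $G$ be a standard Gaussian vector in $\cV$. For $Y\in\cV$ define
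\[
h(Y)=\max_\psi\,\langle Y,e_\psi\rangle,\qquad \gamma(Y)=\min\{t\in\mathbb R:\ Y+tI\in\cS\}.
\]

\begin{theorem}\label{T3}
Fix $k\ge2$. As $d\to\infty$,
\[
\frac{h(G)}{\sqrt d}\to E_k,\qquad \frac{\sqrt d}{N}\,\gamma(G)\to\frac1{E_k}\qquad\text{in }L^1.
\]
\end{theorem}

The first limit is a ground state energy. Closely related limits and bounds are known for multi-species spin glasses and for injective norms of random tensors \cite{Mc,DM,BS}. The second limit is the main point. It says that the single entanglement witness $h(G)I-G$ is asymptotically as strong as all witnesses together.

To prove this we write down a separable decomposition. Each $e_\psi$ is weighted by the likelihood that $\psi$ is an approximate critical point of $\psi\mapsto\langle G,e_\psi\rangle$ at a prescribed height. The resulting operator turns out to be almost an affine function of $G$. Weighting by a planted likelihood is borrowed from pseudo-calibration \cite{BHK}. The estimate which makes it work is a smoothed, determinant-free relative of Subag's second moment calculation \cite{Su}.

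Theorem \ref{T3} is proved in Section \ref{s2}. In Section \ref{s3} it is transferred to the $\theta$-deformed Bures ensemble, giving Theorems \ref{T1} and \ref{T2}. Throughout, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|$ the operator norm. Constants $c,C>0$ may depend on fixed parameters but not on $d$. Standard tools (Slepian's, Dudley's and Urysohn's inequalities, Gaussian concentration, majorisation) can be found in \cite{AS17}.

\section{Separability of Gaussian perturbations of the identity}\label{s2}

The functional $\gamma$ is subadditive and positively homogeneous, and $\gamma(Y+tI)=\gamma(Y)-t$. An operator $Y$ lies in $\cS$ if and only if $\gamma(Y)\le0$. If $Y$ is traceless then $\gamma(Y)\ge0$, and pairing $Y$ with $Y+\gamma(Y)I\in\cS$ gives
\begin{equation}\label{dual}
|Y|^2\le N\,h(Y)\,\gamma(Y).
\end{equation}
Error terms will be removed using two criteria which go back to Gurvits and Barnum \cite{GB02,GB03}.

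\begin{lemma}\label{Lball}
{\rm (i)} We have $\gamma(Y)\le 2^{k/2-1}|Y|$.

{\rm (ii)} Let $k=2$ and $Y=\sum_{i,j}e_{ij}\otimes Y_{ij}$, where the $e_{ij}$ are the $d\times d$ matrix units. Then $\gamma(Y)^2\le\sum_{i,j}\|Y_{ij}\|^2$ whenever $\gamma(Y)\ge0$.
\end{lemma}

\begin{proof}
Part (i) is the separable ball theorem of \cite{GB03}. For (ii), take a symmetric matrix $(m_{ij})$ with $m_{ij}>\|Y_{ij}\|$. Let $\lambda$ be its Perron eigenvalue and $(w_i)$ a positive eigenvector. For $i<j$ the operator
\[
m_{ij}\Big(\frac{w_j}{w_i}e_{ii}+\frac{w_i}{w_j}e_{jj}\Big)\otimes I+e_{ij}\otimes Y_{ij}+e_{ji}\otimes Y_{ij}^*
\]
lies in $\cS$. Indeed, $Y_{ij}/m_{ij}$ is an average of unitary matrices. In the unitary case, diagonalisation exhibits the operator as a sum of tensor products of positive matrices. Also $e_{ii}\otimes(m_{ii}I+Y_{ii})\in\cS$. These operators sum to $Y+\lambda I$, and $\lambda^2\le\sum m_{ij}^2$. Now let $m_{ij}\downarrow\|Y_{ij}\|$.
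\end{proof}

\begin{remark}
Applied to $G$ itself, (ii) gives $\gamma(G)\le(2+o(1))d^{3/2}$ with high probability. This elementary observation already removes the logarithms from the bipartite threshold. It leads to the sufficient condition $a\ge(4+\epsilon)d^3$, which exceeds the true threshold by a factor of about $50$.
\end{remark}

\subsection{The maximum over product states}
We first record a second description of $E_k$.

\begin{lemma}\label{LTheta}
The function
\[
\Theta(\zeta)=\frac k2\log(1+\zeta)-\frac{\zeta(\zeta+2k)}{4(1+\zeta)}
\]
has a unique positive zero $\zeta_k$, and is decreasing for $\zeta>2k-2$. Moreover $\zeta_k>2k-2$ and $E_k^2=(\zeta_k+2k)^2/(1+\zeta_k)$.
\end{lemma}

\begin{proof}
We have $\Theta(0)=0$, $\Theta(\infty)=-\infty$ and $\Theta'(\zeta)=-\zeta(\zeta-2k+2)/(4(1+\zeta)^2)$. This gives the statements about $\Theta$ and $\zeta_k$. The function minimised in (\ref{Ek}) has derivative $-8k\Theta(\zeta)/\zeta^2$, so its minimum is at $\zeta_k$. Using $\Theta(\zeta_k)=0$ to eliminate the logarithm gives the stated value.
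\end{proof}

The following bound is a first moment calculation of the kind made in \cite{ABC,Mc}.

\begin{proposition}\label{Pupper}
We have $\EE h(G)\le(E_k+o(1))\sqrt d$.
\end{proposition}

\begin{proof}
Put $n=2d$, and regard the $v_i$ as points of the real sphere $S^{n-1}$. Let $\xi$ be a real tensor with independent standard Gaussian entries, and set
\[
\Phi(v_1,\dots,v_k)=\langle\xi,\,v_1\otimes v_1\otimes\dots\otimes v_k\otimes v_k\rangle_{\mathbb R}.
\]
The fields $\langle G,e_\psi\rangle$ and $\Phi$ both have variance one. Their covariances are $\prod_i|v_i^*v_i'|^2$ and $\prod_i(\operatorname{Re}v_i^*v_i')^2$. Slepian's inequality therefore gives $\EE h(G)\le\EE\max\Phi$.

At a fixed point of $(S^{n-1})^k$, the gradient of $\Phi$ has $k(n-1)$ independent entries of variance $2$, and the Riemannian Hessian is $H-2\Phi\,I$. Here $\Phi$, the gradient and $H$ are independent. The symmetric matrix $H$ has independent centred Gaussian entries. Off the diagonal, their variance is $2$ within a factor and $4$ between different factors. On the diagonal it is $4$. The variances in each row sum to $(4k-2)n+O(1)$. Hence the mean spectral measure of $\tilde H=H/\sqrt{(4k-2)n}$ converges, with all moments, to the semicircle law on $[-2,2]$; see e.g.\ \cite{AZ}.

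Fix $E'>E_k$. By the Kac--Rice formula \cite[Ch.~6]{AW}, the probability that $\max\Phi\ge E'\sqrt d$ is at most
\begin{equation}\label{KR}
\frac{\vol(S^{n-1})^k}{(4\pi)^{k(n-1)/2}}\int_{E'\sqrt d}^\infty\EE\big[\det(2t-H)\mathbf 1_{H\le2t}\big]\frac{e^{-t^2/2}}{\sqrt{2\pi}}\,dt.
\end{equation}
Write $t=E\sqrt d$. Then $2t/\sqrt{(4k-2)n}=y$, where $y=E/\sqrt{2k-1}$. Lemma \ref{LTheta} shows that $E_k>2\sqrt{2k-1}$, so $y>2+\eta$ on the range of integration, for some $\eta>0$.

We have $\det(y-\tilde H)\mathbf 1_{\tilde H\le y}\le\exp\tr f(\tilde H)$, with $f(s)=\log\max(y-s,\eta)$. Since $f$ is $\eta^{-1}$-Lipschitz, $\tr f(\tilde H)$ is an $O(1)$-Lipschitz function of the underlying standard Gaussian variables. Thus, uniformly in $y$,
\[
\EE\big[\det(y-\tilde H)\mathbf 1_{\tilde H\le y}\big]\le\exp\big(\EE\tr f(\tilde H)+O(1)\big)\le\exp\big(kn\Omega(y)+o(n)\big).
\]
Here $\Omega$ is the logarithmic potential of the semicircle law, given by $\Omega(z+z^{-1})=\log z+\frac12z^{-2}$ for $z>1$.

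Put $y=z+z^{-1}$ and $1+\zeta=(2k-1)z^2$, so that $E^2=(\zeta+2k)^2/(1+\zeta)$. Since $\vol(S^{n-1})=e^{o(n)}(2\pi e/n)^{n/2}$, the integrand in (\ref{KR}), including the prefactor, is at most $e^{o(n)}$ times
\[
\exp n\Big(\frac k2\big[1+\log(2k-1)+2\Omega(y)\big]-\frac{E^2}4\Big)=e^{n\Theta(\zeta)}.
\]
The variable $E$ increases with $\zeta>2k-2$, and $\Theta\sim-E^2/4$ at infinity. By Lemma \ref{LTheta}, (\ref{KR}) therefore tends to zero. Finally, $\max\Phi$ is a $1$-Lipschitz function of $\xi$, so its mean is within $O(1)$ of its median.
\end{proof}

\subsection{A separable operator and its two-point function}
Fix $0<E<E_k$ and $0<r<1$. Let $T_\psi\subset\cV$ be the span of $e_\psi$ and of the tangent space at $e_\psi$ to the manifold of pure product states. It has dimension $\nu=1+2k(d-1)$. Let $\Pi_\psi$ be the orthogonal projection onto $T_\psi$, put $\mu_\psi=E\sqrt d\,e_\psi$, and define
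\[
L_\psi(G)=(1-r)^{-\nu/2}\exp\Big(\frac{|\mu_\psi|^2}2-\frac{|\mu_\psi-\sqrt r\,\Pi_\psi G|^2}{2(1-r)}\Big).
\]
Our separable operator is
\begin{equation}\label{Xi}
\Xi(G)=\int e_\psi L_\psi(G)\,d\psi\ \in\cS,
\end{equation}
where $d\psi$ means that the $v_i$ are independent and uniform on the unit sphere of $\mathbb C^d$.

The function $L_\psi$ is the Mehler kernel of $T_\psi$. In terms of orthonormal Hermite polynomials $\mathrm{He}_\alpha$ on $T_\psi$,
\begin{equation}\label{Mehler}
L_\psi=\sum_{j\ge0}L_\psi^{(j)},\qquad L_\psi^{(j)}=r^{j/2}\sum_{|\alpha|=j}\mathrm{He}_\alpha(\mu_\psi)\,\mathrm{He}_\alpha(\Pi_\psi G).
\end{equation}
This is its expansion in Wiener chaos. In particular $L^{(0)}_\psi=1$ and $L_\psi^{(1)}=\sqrt r\,\langle\mu_\psi,G\rangle$.

For two product vectors $\psi,\psi'$ put
\[
q_i=|v_i^*v_i'|^2,\qquad p=\prod_iq_i=\langle e_\psi,e_{\psi'}\rangle,\qquad p_i=p/q_i .
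\]
Under $d\psi\,d\psi'$ the $q_i$ are independent, with density $(d-1)(1-q)^{d-2}$ on $(0,1)$.

\begin{proposition}\label{Ptwo}
Let $w=\big(\sqrt p,\sqrt{2(p_1-p)},\dots,\sqrt{2(p_k-p)}\big)^{T}$. Let $M$ be the direct sum of
\[
M_0=ww^T-\diag(0,p_1,\dots,p_k)
\]
and a diagonal matrix containing, for each $i$, the entry $-p_i$ once and the entry $\sqrt{pp_i}$ with multiplicity $2(d-2)$. Then $\|M\|\le1$, and $\EE L_\psi L_{\psi'}=F_r(q)$, where
\begin{equation}\label{F}
F_z(q)=\det(1-z^2M^2)^{-1/2}\exp\Big(dE^2\big(1-[(1+zM_0)^{-1}]_{00}\big)\Big).
\end{equation}
Moreover,
\begin{equation}\label{g}
g:=1-[(1+rM_0)^{-1}]_{00}=\frac{rp}{1+rp+2r\kappa},\qquad\kappa=\sum_{i=1}^k\frac{p_i-p}{1-rp_i}.
\end{equation}
\end{proposition}

\begin{proof}
Consider first a single factor. Choose phases so that $v'=\sqrt q\,v+\sqrt{1-q}\,u$, with $u\perp v$ a unit vector. Let $R$ be the unitary involution with $Rv=v'$ and $Ru=\sqrt{1-q}\,v-\sqrt q\,u$, equal to the identity on $\{u,v\}^\perp$. The operator $e=vv^*$ is completed to an orthonormal family by the tangent vectors
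\[
t=\frac{uv^*+vu^*}{\sqrt2},\qquad t'=\frac{i(uv^*-vu^*)}{\sqrt2},\qquad t_b=\frac{bv^*+vb^*}{\sqrt2},
\]
where $b$ runs through a real orthonormal basis of $\{u,v\}^\perp$. In this family, the only non-zero entries of the symmetric form $(A,B)=\langle A,RBR\rangle$ are
\[
(e,e)=q,\quad(e,t)=\sqrt{2q(1-q)},\quad(t,t)=1-2q,\quad(t',t')=-1,\quad(t_b,t_b)=\sqrt q .
\]

An orthonormal basis of $T_\psi$ consists of $e_\psi$ and the tensors in which exactly one factor is replaced by one of these tangent vectors. Conjugating by $R_1\otimes\dots\otimes R_k$ gives an orthonormal basis of $T_{\psi'}$. Multiplying the entries above shows that the matrix of inner products between the two bases is $M$. The block $M_0$ comes from $e_\psi$ and the vectors of type $t$. In particular $\|M\|\le1$.

Let $\xi=\sqrt r\,\Pi_\psi G+\sqrt{1-r}\,\eta$, with $\eta$ an independent standard Gaussian vector in $T_\psi$. Define $\xi'$ in the same way, with independent noise. Then $L_\psi(G)$ is the conditional density of $\xi$ at $\mu_\psi$ given $G$, divided by the unconditional density. So $\EE L_\psi L_{\psi'}$ is the joint density of $(\xi,\xi')$ at $(\mu_\psi,\mu_{\psi'})$, divided by the product of the marginal densities. In the chosen bases, $\xi$ and $\xi'$ are standard Gaussian vectors with cross covariance $rM$. Both $\mu_\psi$ and $\mu_{\psi'}$ have coordinates $(E\sqrt d,0,\dots,0)$. This gives (\ref{F}).

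Finally, $1+rM_0=\diag(1,1-rp_1,\dots,1-rp_k)+rww^T$. The Sherman--Morrison formula now gives (\ref{g}).
\end{proof}

The next inequality is where the constant (\ref{Ek}) enters the construction.

\begin{proposition}\label{Pkey}
Let $J=\sum_{i=1}^k\log\dfrac{1-r^2pp_i}{1-q_i}$. For all $q\in(0,1)^k$ and $0<r<1$,
\[
E_k^2\,g\le J\qquad\text{and}\qquad J\ge\tfrac12\sum_iq_i .
\]
Consequently, for large $d$,
\begin{equation}\label{decay}
F_r(q)\prod_{i=1}^k(d-1)(1-q_i)^{d-2}\le Cd^k\exp\Big(-cd\sum_iq_i\Big).
\end{equation}
\end{proposition}

\begin{proof}
Fix $p$, and write $q_i=e^{s_i}$ with $\log p\le s_i<0$. Each of $J$ and $\kappa$ is then a sum of values of a single function of $s_i$. For $\kappa$ this function is
\[
-\frac1r+\frac{r^{-1}-p}{1-rpe^{-s}},
\]
which is convex. For $J$ it is $\log(1-r^2p^2e^{-s})-\log(1-e^s)$. Its second derivative is $\omega(e^s)-\omega(r^2p^2e^{-s})$, with $\omega(x)=x/(1-x)^2$. This is non-negative because $r^2p^2e^{-s}\le e^s$.

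By Jensen's inequality, replacing every $q_i$ by $m=p^{1/k}$ can only decrease $J$ and $\kappa$, and so can only increase $g$. It suffices to treat this case. Put
\[
\varrho=rm^{k-1},\qquad\zeta=\frac{m(1-\varrho^2)}{1-m}.
\]
Then $J=k\log(1+\zeta)$. Using $1/m=1+(1-\varrho^2)/\zeta$, we find
\[
\frac1g=1+\frac1{\varrho m}+\frac{2k(1-m)}{m(1-\varrho)}=2\Big(1+\frac{2k}\zeta\Big)+\frac{1-\varrho}{\varrho\zeta}\big(1+\zeta-(2k-1)\varrho\big).
\]
The last term is non-negative, since by the arithmetic--geometric mean inequality
\[
1+\zeta=\frac{1-r^2m^{2k-1}}{1-m}\ge\sum_{j=0}^{2k-2}m^j\ge(2k-1)m^{k-1}\ge(2k-1)\varrho .
\]
Hence $J/g\ge2k(1+2k/\zeta)\log(1+\zeta)\ge E_k^2$.

For the second inequality, read indices cyclically. Since $k\ge2$ we have $pp_{i+1}\le q_i^2$. Therefore $J\ge\sum_i\log(1+q_i)\ge\frac12\sum_iq_i$.

The block $M_0$ and the entries $-p_i$ contribute at most $(1-r^2)^{-(2k+1)/2}$ to the determinant factor in (\ref{F}). So the left side of (\ref{decay}) is at most $Cd^k\exp(-(d-2)J+dE^2g)$. The bound (\ref{decay}) follows because $E<E_k$.
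\end{proof}

\subsection{The expansion in Wiener chaos}
Let $\Xi_j=\int e_\psi L_\psi^{(j)}d\psi$, and write $\Xi_{\ge3}=\Xi-\Xi_0-\Xi_1-\Xi_2$. Applying the identity
\[
\int vv^*\tr(Avv^*)\,dv=\frac{A+(\tr A)I}{d(d+1)}
\]
in each factor gives
\begin{equation}\label{Xi01}
\Xi_0=\frac IN,\qquad\Xi_1=\tau\sum_{S\subset\{1,\dots,k\}}(\tr_SG)\otimes I_S,\qquad\tau=\frac{E\sqrt{rd}}{d^k(d+1)^k}.
\end{equation}
Here $\tr_S$ is the partial trace over the factors in $S$. The term with $S=\emptyset$ is $\tau G$. We will show that all further terms of $\Xi$ are negligible. The notation $\tilde O$ hides powers of $\log d$.

\begin{proposition}\label{Pchaos}
We have $\EE|\Xi_2|^2=\tilde O(d^{2-3k})$ and $\EE|\Xi_{\ge3}|^2=\tilde O(d^{3-4k})$.
\end{proposition}

\begin{proof}
Write $F_z(q)=\sum_jf_j(q)z^j$. Proposition \ref{Ptwo} holds for every $r\in(0,1)$, so (\ref{Mehler}) gives $\EE L_\psi^{(j)}L_{\psi'}^{(j)}=r^jf_j(q)$. With $\EE_q$ the average over the $q_i$, it follows that
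\[
\EE|\Xi_2|^2=r^2\,\EE_q[pf_2],\qquad\EE|\Xi_{\ge3}|^2=\EE_q\big[p\,(F_r-1-rf_1-r^2f_2)\big].
\]

Put $\delta=(\log d)^2/d$. The region $\max_iq_i>\delta$ contributes $O(e^{-c\log^2d})$ to both averages. For $F_r$ this follows from (\ref{decay}). For the other terms, the region has probability at most $ke^{-(d-1)\delta}$, while $|f_1|+|f_2|\le Cd^2$ by (\ref{F}).

Now suppose that $\max_iq_i\le\delta$, and let $\mathbf e$ be the first coordinate vector. The form of $M$ shows that
\[
M_{00}=p\le\delta^k,\quad\|M\|\le C\delta^{k-1},\quad|M\mathbf e|^2=p|w|^2\le C\delta^{2k-1},\quad\tr M^2\le Cd\delta^{2k-1}.
\]
Put $\Lambda=(d\delta^k)^{-1}$. Then $\Lambda\to\infty$ and $\Lambda\|M\|\le C/(d\delta)\to0$. For complex $|z|\le\Lambda$ we have
\[
\log F_z=-\tfrac12\tr\log(1-z^2M^2)+dE^2\big(zp-z^2\,\mathbf e^TM(1+zM)^{-1}M\mathbf e\big).
\]
Its modulus is at most $C(d\delta^k\Lambda+d\delta^{2k-1}\Lambda^2)$, which is bounded. Cauchy's estimate gives $|f_j|\le C\Lambda^{-j}$, with $C$ independent of $j$. This region therefore contributes at most $C\delta^k\Lambda^{-2}$ and $C\delta^k\Lambda^{-3}$ to the two averages.
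\end{proof}

We must compare these terms with $I/N$, that is, show that their $\gamma$ is $o(d^{-k})$. Lemma \ref{Lball}(i) achieves this in every case except $\Xi_2$ with $k=2$. In that case an extra factor is gained from symmetry, by iterating the noncommutative Khintchine inequality as in Haagerup and Pisier \cite{HP}.

\begin{lemma}\label{Lsecond}
Let $k=2$. Let $Y(G)$ be a $d\times d$ matrix with entries in the second Wiener chaos, such that $Y((I\otimes V)G(I\otimes V)^*)=VY(G)V^*$ for all $V\in U(d)$. Then
\[
\EE\|Y\|^2\le C\,\frac{\log^2d}d\,\EE|Y|^2 .
\]
\end{lemma}

\begin{proof}
Let $\xi_\alpha$ be orthonormal coordinates of $G$. Write $Y=\sum y_{\alpha\beta}(\xi_\alpha\xi_\beta-\delta_{\alpha\beta})$, with matrices $y_{\alpha\beta}=y_{\beta\alpha}$, and put $\sigma^2=\sum|y_{\alpha\beta}|^2=\frac12\EE|Y|^2$.

Let $\xi',\xi''$ be independent standard Gaussian vectors with $\xi=(\xi'+\xi'')/\sqrt2$. Then $Y=2\,\EE[\sum y_{\alpha\beta}\xi_\alpha'\xi''_\beta\mid\xi]$. By Jensen's inequality it suffices to estimate the decoupled sum.

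For $n_1\times n_2$ matrices $A_\alpha$, the noncommutative Khintchine inequality (see \cite[Ch.~4]{Tr}) bounds $\EE\|\sum\xi_\alpha A_\alpha\|^2$ by $C\log(n_1+n_2)$ times the larger of the squared norms of the block row and the block column formed from the $A_\alpha$. Apply it to $\xi'$ and then to $\xi''$. This gives
\[
\EE\|Y\|^2\le C\log^2d\ \max_{B}\|B\|^2,
\]
where $B$ runs over the arrangements of the $y_{\alpha\beta}$ as a block row, as a block column, and as the square block matrix $[y_{\alpha\beta}]_{\alpha,\beta}$.

Each such $B$ has $|B|=\sigma$. By hypothesis, it is an intertwiner
\[
\mathbb C^d\otimes\cV_{\mathbb C}^{\otimes j}\to\mathbb C^d\otimes\cV_{\mathbb C}^{\otimes(2-j)},\qquad j\in\{0,1,2\},
\]
of representations of $U(d)$. On these spaces the central element $e^{i\phi}I$ acts as $e^{i\phi}$, so they contain no power of the determinant character. Every other irreducible representation of $U(d)$ has dimension at least $d$. Thus each eigenvalue of $B^*B$ has multiplicity at least $d$, and $\|B\|^2\le\sigma^2/d$.
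\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We first prove that
\begin{equation}\label{gup}
\EE\gamma(G)\le(1+o(1))\,d^{k-1/2}/E_k .
\end{equation}
Argue by induction on $k$, assuming the bound $\EE\gamma(G)\le Cd^{j-1/2}$ for $j$ factors when $1\le j<k$. For $j=1$ this holds because $\gamma(G)\le\|G\|$.

Since $\gamma(\Xi)\le0$ by (\ref{Xi}), subadditivity and (\ref{Xi01}) give
\[
\tau\gamma(G)\le\frac1N+\tau\sum_{S\ne\emptyset}\gamma\big(-(\tr_SG)\otimes I_S\big)+\gamma(-\Xi_2)+\gamma(-\Xi_{\ge3}).
\]
We estimate the expectations of the last three terms.

For a proper non-empty subset $S$, the operator $\tr_SG$ is $d^{|S|/2}$ times a standard Gaussian operator on $k-|S|$ factors. The induction hypothesis bounds the corresponding expectation by $Cd^{k-1}$. When $S$ is the whole set the term is $\tr G$, which has mean zero. The sum therefore contributes at most $C\tau d^{k-1}=o(d^{-k})$.

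By Lemma \ref{Lball}(i) and Proposition \ref{Pchaos}, the mean of $\gamma(-\Xi_{\ge3})$ is at most $\tilde O(d^{3/2-2k})=o(d^{-k})$. In the same way the mean of $\gamma(-\Xi_2)$ is at most $\tilde O(d^{1-3k/2})$, which is $o(d^{-k})$ when $k\ge3$.

For $k=2$, note that $\Xi$ commutes with conjugation by $I\otimes V$, and hence so does $\Xi_2$. Lemma \ref{Lsecond} thus applies to each block of $\Xi_2$. By Lemma \ref{Lball}(ii),
\[
\EE\gamma(-\Xi_2)\le C\,\frac{\log d}{\sqrt d}\,\big(\EE|\Xi_2|^2\big)^{1/2}=\tilde O(d^{-5/2})=o(d^{-2}).
\]

Altogether, $\EE\gamma(G)\le(1+o(1))/(N\tau)=(1+o(1))\,d^{k-1/2}/(E\sqrt r)$. Letting $E\uparrow E_k$ and $r\uparrow1$ proves (\ref{gup}).

Let $G_0=G-(\tr G/N)I$. Replacing $G$ by $G_0$ changes $h$ and $\gamma$ by $\pm\tr G/N$, which tends to zero in $L^1$. Also $|G_0|/N\to1$ in probability. By Proposition \ref{Pupper} and Gaussian concentration, $h(G_0)\le(E_k+\epsilon)\sqrt d$ with probability tending to one, for every $\epsilon>0$. Inequality (\ref{dual}) then shows that the non-negative variable $\sqrt d\,\gamma(G_0)/N$ exceeds $1/E_k-\epsilon$ with probability tending to one, again for every $\epsilon>0$. Together with (\ref{gup}), this gives its convergence to $1/E_k$ in $L^1$.

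Using (\ref{dual}) once more gives the matching lower bound in probability for $h(G_0)/\sqrt d$. Its convergence in $L^1$ follows in the same way from Proposition \ref{Pupper}.
\end{proof}

\section{Separability in the $\theta$-deformed Bures ensemble}\label{s3}

The pair interaction in (\ref{pdf}) equals $(x_j-x_i)^2\chi(x_i,x_j)$, where
\[
\chi(x,y)=\frac{x^\theta-y^\theta}{x^2-y^2},\qquad\chi(1,1)=\frac\theta2 .
\]
With respect to Lebesgue measure on the positive definite matrices, $X$ therefore has density proportional to $W(X)e^{-\tr X}$, where
\[
W(X)=\prod_{i<j}\chi(x_i,x_j)\prod_jx_j^a .
\]
With $t=x/y$ we have
\begin{equation}\label{lip}
\big|x\,\partial_x\log\chi(x,y)\big|=\Big|\frac{\theta t^\theta}{t^\theta-1}-\frac{2t^2}{t^2-1}\Big|\le C_\theta ,
\end{equation}
because the expression in $t$ has finite limits at $0$, $1$ and $\infty$.

For a set $K$ of Hermitian matrices of trace one, let $\vrad K$ be the radius of the Euclidean ball of dimension $N^2-1$ with the same volume. We write $\mathrm{Sep}$ for the set of separable states. The set of all states has volume radius $(1+o(1))e^{-1/4}N^{-1/2}$; see \cite{Sz}.

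\subsection{The partition function and the volume of the separable states}
We begin with Lebesgue measure.

\begin{proposition}\label{Pvol}
We have $\vrad\mathrm{Sep}\sim E_k\sqrt d/N$. The same holds for the subset of $\mathrm{Sep}$ on which $\|N\rho-I\|\le3E_k\sqrt{d/N}$.
\end{proposition}

\begin{proof}
Urysohn's inequality gives $\vrad\mathrm{Sep}\le\EE h(G_0)/\EE|G_0|$, which is asymptotic to $E_k\sqrt d/N$.

The matrix $Y=G_0/|G_0|$ is uniform on the traceless unit sphere. With probability tending to one, $\|Y\|\le3/\sqrt N$ and, by Theorem \ref{T3}, $\gamma(Y)\le(1+\epsilon)/(E_k\sqrt d)$. For such $Y$, the matrix $I/N+tY$ lies in the stated subset whenever $0\le t\le E_k\sqrt d/((1+\epsilon)N)$. Integration in polar coordinates gives the lower bound.
\end{proof}

Let $Z_N(a,\theta)$ be the integral of (\ref{pdf}) over $x_1<\dots<x_N$, and put $\alpha_j=a+1+\theta(j-1)$. By \cite[Lemma 3.1]{FL}, $Z_N$ is the Pfaffian, bordered by the entries $\Gamma(\alpha_j)$ when $N$ is odd, of the matrix with entries
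\[
\iint_{\mathbb R_+^2}\frac{y-x}{y+x}\,x^{\alpha_i-1}y^{\alpha_j-1}e^{-x-y}\,dx\,dy=\Gamma(\alpha_i)\Gamma(\alpha_j)\frac{\alpha_j-\alpha_i}{\alpha_j+\alpha_i}.
\]
Schur's Pfaffian identity then gives
\begin{equation}\label{ZN}
Z_N(a,\theta)=\prod_{j=1}^N\Gamma(\alpha_j)\prod_{i<j}\frac{\alpha_j-\alpha_i}{\alpha_j+\alpha_i}.
\end{equation}

\begin{proposition}\label{Plow}
The lower bound in Theorem \ref{T2} holds, and it is the limit when $\theta=2$ and $a\ge0$.
\end{proposition}

\begin{proof}
Put $A=\sum_j\alpha_j$ and $z(a,\theta)=N^AZ_N(a,\theta)/\Gamma(A)$. The function $W$ is homogeneous of degree $A-N^2$. Integrating out the trace shows that, with respect to the uniform probability measure on states, $\rho$ has density
\[
\frac{z(0,2)}{z(a,\theta)}\,W(N\rho).
\]
Up to errors $o(N^2)$, we have
\[
\sum_j\log\Gamma(\alpha_j)=\frac{\theta N^2}2\log(\theta N)-\frac{3\theta N^2}4,\qquad\sum_{i<j}\log\frac{\alpha_j-\alpha_i}{\alpha_j+\alpha_i}=-N^2\log2 .
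\]
Since $A=\theta N^2/2+O(N)$, (\ref{ZN}) and Stirling's formula give
\[
N^{-2}\log z(a,\theta)\to(\theta/2-1)\log2-\theta/4 .
\]
On the subset in Proposition \ref{Pvol}, $W(N\rho)^{1/N^2}\to\sqrt{\theta/2}$ uniformly. Hence
\[
P_d(a,\theta)^{1/N^2}\ge(1+o(1))\,\sqrt{\theta/2}\;2^{1-\theta/2}e^{\theta/4-1/2}\cdot e^{1/4}E_k\sqrt{d/N},
\]
and the constant on the right is $c_\theta E_k$.

For $\theta=2$ and $a\ge0$ we have $W(N\rho)=\det(N\rho)^a\le1$ for every state. The first part of Proposition \ref{Pvol} then gives the reverse inequality.
\end{proof}

\subsection{An upper bound for all $\theta$}
The density $W$ can be very large at states with many small eigenvalues. We deal with this by estimating the proportion of separable matrices near an arbitrary positive matrix. The estimate uses only the dimension and the degree of the variety of product vectors.

\begin{lemma}\label{Ldeg}
For an invertible $N\times N$ matrix $B$, let $K_B$ be the set of elements of $B\cS B^*$ of trace one. Then $\vrad K_B\le C\sqrt d/N$, uniformly in $B$.
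\end{lemma}

\begin{proof}
The set $K_B$ is the convex hull of the projections $\phi\phi^*$, where $\phi$ is a unit vector and $[\phi]$ lies in the image $\mathcal X$ of the Segre variety under $B$. This image has complex dimension $n=k(d-1)$ and degree $n!/((d-1)!)^k\le k^n$. By Wirtinger's theorem its Fubini--Study volume is at most $k^n\pi^n/n!$.

Take the affine chart centred at any point of $\mathcal X$, and let $0<t\le1$. By Lelong's inequality, the part of $\mathcal X$ in the ball of radius $t$ has Euclidean volume at least $t^{2n}\pi^n/n!$; see \cite{Ch} for both results. On this ball, Fubini--Study lengths are at least half of Euclidean lengths. So this part has Fubini--Study volume at least $(t/2)^{2n}\pi^n/n!$.

A packing argument now shows that the projections $\phi\phi^*$ can be covered by $(C/t)^{2n}$ Hilbert--Schmidt balls of radius $t$. Dudley's inequality gives $\EE\max_{\rho\in K_B}\langle G,\rho\rangle\le C\sqrt d$. Urysohn's inequality completes the proof.
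\end{proof}

\begin{proposition}\label{Pup}
Fix $\theta>0$ and $b>0$. Uniformly for $-1<a\le bN$,
\[
P_d(a,\theta)\le\big(C\sqrt{d/N}\big)^{N^2}.
\]
\end{proposition}

\begin{proof}
The measure $dm=(\det X)^{-N}dX$ on positive definite matrices is invariant under $X\mapsto BXB^*$. Let $\mathcal B(Y)=\{X:Y/2\le X\le2Y\}$. The relation $X\in\mathcal B(Y)$ is symmetric in $X$ and $Y$, and $m(\mathcal B(Y))=m(\mathcal B(I))$.

On $\mathcal B(I)$, the density of $m$ lies between $2^{-N^2}$ and $2^{N^2}$, and $\tr X\le2N$. Let $\omega_N$ be the volume of the Euclidean unit ball of $\cV$. By Lemma \ref{Ldeg} with $B=Y^{-1/2}$,
\[
m(\cS\cap\mathcal B(Y))=m(B\cS B^*\cap\mathcal B(I))\le(C\sqrt d)^{N^2}\omega_N .
\]
On the other hand, $\mathcal B(I)$ contains $\{X:\|X-I\|\le\frac12\}$. Most points of the unit sphere of $\cV$ have operator norm at most $3/\sqrt N$, so $m(\mathcal B(I))\ge(c\sqrt N)^{N^2}\omega_N$. Therefore
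\begin{equation}\label{frac}
m(\cS\cap\mathcal B(Y))\le\big(C\sqrt{d/N}\big)^{N^2}m(\mathcal B(I))\qquad\text{for every }Y>0 .
\end{equation}

The law of $X$ is proportional to $\Psi\,dm$, where $\Psi(X)=(\det X)^NW(X)e^{-\tr X}$. If $X\in\mathcal B(Y)$, then $\tr X\ge\tr Y/2$, and the ordered eigenvalues of $X$ are within a factor $4$ of those of $Y/2$. By (\ref{lip}) and the restriction on $a$, it follows that $\Psi(X)\le C^{N^2}\Psi(Y/2)$. Using this and (\ref{frac}),
\[
\int_\cS\Psi\,dm=\frac1{m(\mathcal B(I))}\int dm(Y)\int_{\cS\cap\mathcal B(Y)}\Psi\,dm\le\big(C\sqrt{d/N}\big)^{N^2}\int\Psi(Y/2)\,dm(Y).
\]
The last integral equals $\int\Psi\,dm$, by the invariance of $m$.
\end{proof}

Propositions \ref{Plow} and \ref{Pup} together prove Theorem \ref{T2}.

\subsection{The separability threshold}
When $a$ is much larger than $N$, the eigenvalues in (\ref{pdf}) behave like those of the Gaussian unitary ensemble. Let $s_1<\dots<s_N$ be the quantiles of order $j/N$ of the semicircle law on $[-2,2]$.

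\begin{lemma}\label{Lsc}
Suppose that $a/N\to\infty$. Then the ordered eigenvalues in {\rm(\ref{pdf})} satisfy
\[
\max_j\Big|\frac{x_j-a}{\sqrt{aN}}-s_j\Big|\to0\qquad\text{in probability}.
\]
\end{lemma}

\begin{proof}
For $\theta=2$ and integer $a$, this is the convergence of a complex Wishart matrix to the semicircle law \cite{BY}, together with the convergence of its extreme eigenvalues; see \cite{ASY} or \cite[Ch.~6]{AS17}.

In general, choose integers $a_\pm=a+O(N)$ with $a_+-a\ge C_\theta N$ and $a-a_-\ge C_\theta N$. By (\ref{lip}), the ratio of (\ref{pdf}) to the Wishart PDF with parameter $a_-$ is increasing in each $x_j$. Its ratio to the Wishart PDF with parameter $a_+$ is decreasing in each $x_j$.

On the ordered sector, a Wishart PDF satisfies the FKG lattice condition, since $\partial_x\partial_y\log(y-x)^2>0$. The FKG inequality \cite{KR} therefore places $(x_1,\dots,x_N)$ stochastically between the two Wishart spectra. The result follows because $a_\pm-a=o(\sqrt{aN})$.
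\end{proof}

The comparison by majorisation in the following proof is due to Aubrun, Szarek and Ye \cite{ASY}.

\begin{proof}[Proof of Theorem \ref{T1}]
It suffices to consider sequences $a=a(d)$ along which $a/N$ either is bounded or tends to infinity. In the first case $a=o(a_*)$, and Proposition \ref{Pup} gives $P_d(a,\theta)\to0$. Suppose then that $a/N\to\infty$.

Realise $G$ as $U\diag(y)U^*$, with the same $U$ as in $X$, and with ordered eigenvalues $y$ independent of $U$ and $x$. We have $\max_j|y_j/\sqrt N-s_j|\to0$ in probability. By Lemma \ref{Lsc},
\[
\frac{X-aI}{\sqrt a}=G+U\diag(\beta)U^*,\qquad\max_j|\beta_j|=o(\sqrt N)\ \text{in probability}.
\]
We claim that $\gamma(\pm U\diag(\beta)U^*)=o(d^{k-1/2})$ in probability. The mean of the $\beta_j$ contributes $o(\sqrt N)$, which is negligible. So let $\beta^0$ and $y^0$ be the vectors $\beta$ and $y$ with their means subtracted.

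The sum of the $j$ largest entries of $y^0$ is a concave function of $j$. It vanishes at $j=0$ and $j=N$, and at $j=\lfloor N/2\rfloor$ it exceeds $cN^{3/2}$ with probability tending to one. It is then at least $c\sqrt N\min(j,N-j)$ for all $j$. The corresponding sums for $\pm\beta^0$ are at most $\max_i|\beta_i^0|\min(j,N-j)$. Hence $\pm\beta^0$ is majorised by $\eta y^0$, where $\eta\to0$ in probability.

The function $\Upsilon(v)=\EE_U\gamma(U\diag(v)U^*)$ is convex, symmetric and positively homogeneous. Thus $\Upsilon(\pm\beta^0)\le\eta\Upsilon(y^0)$. By Theorem \ref{T3}, $\EE\Upsilon(y^0)=\EE\gamma(G_0)=O(d^{k-1/2})$. Since $\gamma$ is non-negative on traceless matrices, Markov's inequality proves the claim.

Subadditivity of $\gamma$ and Theorem \ref{T3} now give
\[
\frac{\gamma(X)}{\sqrt a}=\gamma\Big(\frac{X-aI}{\sqrt a}\Big)-\sqrt a=(1+o(1))\sqrt{a_*}-\sqrt a
\]
in probability. The state $\rho$ is separable exactly when $\gamma(X)\le0$, and the theorem follows.
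\end{proof}

\section{Conclusion and discussion}
At the hard edge, the ensembles (\ref{pdf}) with different $\theta$ have different limits \cite{FL}. The transition from entanglement to separability has turned out to be common to all of them. It is fixed by the ground state energy of a spherical spin glass, which is attained from both sides: by one entanglement witness, and by the separable decomposition (\ref{Xi}). In geometric terms, Theorem \ref{T3} says that the support function and the radial function of $\mathrm{Sep}-I/N$ are both asymptotic to $E_k\sqrt d/N$ in almost every direction.

Theorem \ref{T2} does not identify the limit when $\theta\ne2$. Its lower bound counts only the states close to $I/N$. We expect that these dominate for the Bures measure, so that the limit at $\theta=1$ is $E_k$, but we have proved only that the upper limit is finite. The width of the transition window in Theorem \ref{T1} is also left open, as is the regime in which $d$ is fixed and the number of parties grows.

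\end{document}
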